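\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\clF}{\mathcal{F}}
\newcommand{\clK}{\mathcal{K}}
\newcommand{\clR}{\mathcal{R}}
\newcommand{\clC}{\mathcal{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Psh}{\mathcal{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Top}{\mathsf{Top}_\infty}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\LGpd}{\mathsf{Gpd}_\infty(\mathsf{Loc})}
\newcommand{\rw}{\rightarrow}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
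\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Localic $\infty$-groupoids modelling $\infty$-topoi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the representation theorem of Joyal and Tierney to all $\infty$-topoi. Every $\infty$-topos consists of the equivariant sheaves on a localic $\infty$-groupoid, and the $\infty$-category of $\infty$-topoi is a localization of the ordinary category of localic $\infty$-groupoids. An $n$-topos can be represented by a strict $n$-fold localic groupoid satisfying the weak globularity condition.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that every $\infty$-topos can be represented by a simplicial locale satisfying the Kan condition. No hypothesis of hypercompleteness or boundedness is needed.

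Joyal and Tierney \cite{JT} showed that every Grothendieck topos is the category of equivariant sheaves on an open localic groupoid. They cover the topos by a locale and then descend along the cover. Moerdijk \cite{Mo} described the category of topoi as a category of fractions of a category of localic groupoids. Joyal and Moerdijk \cite{JM1}, \cite{JM2} found covers which are connected, locally connected and acyclic for sheaf cohomology. Butz and Moerdijk \cite{BM} obtained topological groupoids for topoi with enough points.

For the $n$-topoi and $\infty$-topoi of \cite{HTT} the problem is to find such a representation by higher localic groupoids. The $\infty$-topoi which have an \'etale cover by a locale were studied by Carchedi \cite{Ca}, but already for ordinary topoi this is a special class. Lurie \cite[Appendix A.4]{SAG} covers any $\infty$-topos by a Boolean locale, but this cover sees only the hypercompletion. To our knowledge the general problem has remained open, even for $n$-topoi with $2\leq n<\infty$.

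There are two obstacles. First, an object of an $\infty$-topos carries coherence data in all dimensions, so it is not determined by an enumeration of its elements. Second, a left exact localization of an $\infty$-topos need not come from a Grothendieck topology, and a subtopos of a locale need not be a locale. An $\infty$-topos can therefore contain a great deal which is invisible to its truncated objects. For instance, parametrized spectra form an $\infty$-topos \cite{Ho} with the same truncated objects as the $\infty$-topos of spaces.

Our approach has a parallel in Paoli's work \cite{Pa}, from which we take the weak globularity condition. There a weak higher structure is made strict by replacing its sets of cells with larger objects which are only \emph{homotopically discrete}. The replacement is built, following Power \cite{Po}, from the adjunction between diagrams and their underlying families of objects. For us the counterpart of the map from a homotopically discrete object to its discretization is a \emph{contractible cover}: a locally contractible geometric morphism with fully faithful inverse image. Such covers are stable under infinite products and towers, so the replacement can be repeated as often as necessary.

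We use them against both obstacles. We first resolve an $\infty$-category by a freely generated poset. We then replace the \emph{property} that a map of sheaves is invertible by a homotopically discrete \emph{locale of witnesses} to this property. The outcome, Theorem \ref{the-cover}, is that every $\infty$-topos $\X$ has a contractible cover
\[
\Sh(L)\rw \X
\]
with $L$ a locale. In particular every $\infty$-topos, parametrized spectra included, is a full subcategory of some $\Sh(L)$ closed under limits and colimits.

The dual of the adjunction used in \cite{Pa} then turns homotopy coherent diagrams of $\infty$-topoi into strict diagrams of locales. Our main result, Theorem \ref{the-main}, states that the functor of equivariant sheaves
\[
\BB:\LGpd\rw\Top,\qquad \BB G=\lim_{[k]\in\Delta}\Sh(G_k),
\]
is essentially surjective, and exhibits the $\infty$-category of $\infty$-topoi as a localization of the ordinary category of localic $\infty$-groupoids. In Theorem \ref{the-nfold} we represent each $n$-topos by a localic $n$-groupoid, and also by a strict $n$-fold localic groupoid satisfying the weak globularity condition. For $n=1$ this gives back the theorem of Joyal and Tierney.

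Several ingredients come from other work. We rely on the base change theorem of Martini and Wolf \cite{MW} and on the description of subtopoi in \cite{ABFJ}. The poset of Proposition \ref{pro-poset} plays the role of the locale of enumerations of \cite{JT} and \cite{JM2}; its construction resembles the replacement of a filtered $\infty$-category by a directed poset in \cite[\S 5.3.1]{HTT}. Refining a simplicial object by coinduced covers is a technique of Pridham \cite{Pr} for algebraic stacks. Our use of joins adapts the use of ordinal sum by Blanc and Paoli \cite{BP}.

Section \ref{sec-prelim} collects the background. Section \ref{sec-covers} establishes the properties of contractible covers, and Section \ref{sec-locale} constructs such a cover by a locale. Section \ref{sec-strict} contains the strictification of diagrams and the main theorem. Section \ref{sec-nfold} treats $n$-topoi.

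\section{Preliminaries}\label{sec-prelim}

In this section we fix notation and recall known results. Large categories are treated as small ones in a larger universe.

\subsection{Higher topoi}\label{sbs-topoi}
We write $\Sp$ for the $\infty$-category of spaces and $\Psh(C)$ for the presheaves of spaces on $C$. Objects of $C$ are identified with representable presheaves. Let $\Top$ be the $(\infty,1)$-category of $\infty$-topoi and geometric morphisms. A morphism $f:\Y\rw\X$ has an inverse image $f^*$ and a direct image $f_*$. We often omit $f^*$ from the notation.

The $\infty$-category $\Top$ has small limits and colimits. A colimit is computed as the limit of the underlying $\infty$-categories along the inverse images, and a cofiltered limit as their limit along the direct images \cite[6.3.2.3, 6.3.3.1, 6.3.4.7]{HTT}.

\subsection{Locales}\label{sbs-locales}
An $\infty$-topos $\X$ is \emph{$n$-localic} if, for all $\T$, geometric morphisms $\T\rw\X$ are the same as geometric morphisms between the $n$-topoi of $(n-1)$-truncated objects. We use the following facts from \cite[\S 6.4.5]{HTT}.
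\begin{itemize}
\item[a)] The $n$-localic $\infty$-topoi are reflective in $\Top$, and the reflection does not change the $(n-1)$-truncated objects. An $n$-localic $\infty$-topos is generated under colimits by these objects. Every $n$-topos consists of the $(n-1)$-truncated objects of an $n$-localic $\infty$-topos.
\item[b)] The functor $L\mapsto\Sh(L)$ of sheaves of spaces identifies the ordinary category $\Loc$ of locales with the $0$-localic $\infty$-topoi. We write $L$ for $\Sh(L)$. By a), \emph{locales are closed under limits in $\Top$}.
\item[c)] If $D$ is a poset with finite meets, then $\Psh(D)$ is a locale.
\end{itemize}
The opens of a locale are its subterminal sheaves. Morphisms from $\T$ to the Sierpi\'nski locale $\Psh([1])$ correspond to subterminal objects of $\T$.

A map $f$ of locales is an \emph{open surjection} if $f^*$ is injective on opens and has a left adjoint $\exists_f$ on opens with $\exists_f(f^*U\wedge V)=U\wedge\exists_fV$. Open surjections are stable under composition and base change \cite{JT}.

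\subsection{Subtopoi}\label{sbs-sub}
A \emph{subtopos} is an accessible left exact localization. The following is a case of the main theorem of \cite{ABFJ}.

\begin{theorem}[\cite{ABFJ}]\label{the-sub}
For each map $\phi$ in an $\infty$-topos $\X$ there is a subtopos $\X[\phi^{-1}]$ through which a morphism $g:\T\rw\X$ factors, essentially uniquely, if and only if $g^*\phi$ is invertible. If $\phi$ is a monomorphism, its objects are those which are local for all base changes of $\phi$.
\end{theorem}

Every subtopos has this form: take for $\phi$ the coproduct of a set of maps generating the localization. By the universal property, the base change of $\X[\phi^{-1}]$ along $f:\Y\rw\X$ is the subtopos $\Y[(f^*\phi)^{-1}]$.

\subsection{Contractibility and localization}

\begin{lemma}\label{lem-crit}\
\begin{itemize}
\item[a)] A nonempty $\infty$-category $\clF$ is weakly contractible if every functor from a finite poset to $\clF$ is null-homotopic on classifying spaces.
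\item[b)] Let $F:\clR\rw\clC$ be a functor such that, for all $m\geq0$, the homotopy fibres of $\Fun([m],\clR)\rw\Fun([m],\clC)$ are weakly contractible. Then $F$ exhibits $\clC$ as the localization of $\clR$ at the maps inverted by $F$.
\end{itemize}
\end{lemma}
\begin{proof}
a) By simplicial approximation, a map from a sphere to the classifying space of $\clF$ is represented on an iterated barycentric subdivision of some $\partial\Delta^k$. This is the nerve of a finite poset.

b) This criterion goes back to Hinich \cite{Hi}. Let $W$ be the class of maps inverted by $F$. The Rezk nerve of $(\clR,W)$ is, in degree $m$, the classifying space of $\Fun([m],\clR)\times_{\Fun([m],\clC)}\Map([m],\clC)$. By hypothesis it maps by an equivalence to $\Map([m],\clC)$. The claim follows because the Rezk nerve presents the localization \cite{MG}, \cite{AC}.
\end{proof}

\section{Contractible covers}\label{sec-covers}

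In this section we define contractible covers. Proposition \ref{pro-closure} gives their stability properties, and Lemmas \ref{lem-dense} and \ref{lem-presheaf} give two ways to recognize them.

\subsection{The definition of contractible cover}

\begin{definition}\label{def-cover}
A geometric morphism $f:\Y\rw\X$ is \emph{locally contractible} if $f^*$ has a left adjoint $f_!$ and, for all $A\rw B$ in $\X$ and $Y\rw f^*B$ in $\Y$, the canonical map
\begin{equation}\label{eq-proj}
f_!(f^*A\times_{f^*B}Y)\rw A\times_B f_!Y
\end{equation}
is invertible. It is a \emph{contractible cover} if in addition $f^*$ is fully faithful.
\end{definition}

\begin{remark}\label{rem-cover}\
\begin{itemize}
\item[a)] Since colimits are universal, it suffices to check \eqref{eq-proj} for $Y$ in a class of objects generating $\Y$ under colimits.
\item[b)] For $B=1$ and $Y=1$, \eqref{eq-proj} reads $f_!f^*A\simeq A\times f_!1$. So a locally contractible $f$ is a contractible cover exactly when $f_!1\simeq1$.
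\item[c)] A contractible cover between locales is an open surjection, with $\exists_f=\tau_{\leq-1}f_!$.
\end{itemize}
\end{remark}

Martini and Wolf identify the locally contractible morphisms with the smooth ones. We need the following half of their result.

\begin{theorem}[\cite{MW}]\label{the-bc}
Let $f:\Y\rw\X$ be locally contractible and let $g:\X'\rw\X$ be any geometric morphism. Denote by $f'$ and $g'$ the projections of $\X'\times_\X\Y$ to $\X'$ and $\Y$. Then $f'$ is locally contractible, and the canonical map $f'_!g'^*\rw g^*f_!$ is invertible.
\end{theorem}

\subsection{Properties of contractible covers}

\begin{proposition}\label{pro-closure}\
\begin{itemize}
\item[a)] Contractible covers are stable under composition and base change.
\item[b)] Let $(\Y_i)$ be an inverse system over a directed poset whose transition maps $f_{ji}:\Y_j\rw\Y_i$ are contractible covers. Then the projections $\pi_i:\Y=\lim_j\Y_j\rw\Y_i$ are contractible covers.
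\item[c)] A small product of contractible covers is a contractible cover. So is the fibre product of a small family of contractible covers of $\X$.
\end{itemize}
\end{proposition}
\begin{proof}
a) Composition is immediate. For base change, Theorem \ref{the-bc} gives local contractibility and $f'_!1\simeq g^*f_!1\simeq1$.

b) Fix $i$. The $\infty$-category $\Y$ is the limit of the $\Y_j$, $j\geq i$, along the direct images. Let $X\in\Y_i$. The units $f_{ji}^*X\rw f_{kj*}f_{ki}^*X$ are invertible, so the $f_{ji}^*X$ form an object of $\Y$. The space of maps from it to $Z\in\Y$ is
\[
\lim_{j\geq i}\Map(f_{ji}^*X,\pi_{j*}Z)\simeq\Map(X,\pi_{i*}Z),
\]
so this object is $\pi_i^*X$. Thus $\pi_{j*}\pi_i^*\simeq f_{ji}^*$, and the case $j=i$ shows that $\pi_i^*$ is fully faithful. The functors $\pi_{j*}$ preserve limits and are jointly conservative, and the $f_{ji}^*$ preserve limits. Hence $\pi_i^*$ preserves limits and has a left adjoint $\pi_{i!}$. As this holds for every index,
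\[
\pi_{i!}\pi_j^*\simeq f_{ji!}\pi_{j!}\pi_j^*\simeq f_{ji!}\qquad (j\geq i).
\]
Joint conservativity also shows that the objects $\pi_j^*Y'$, with $j\geq i$ and $Y'\in\Y_j$, generate $\Y$ under colimits. A map $\pi_j^*Y'\rw\pi_i^*B$ comes from a map $Y'\rw f_{ji}^*B$, and for it formula \eqref{eq-proj} for $\pi_i$ reduces to formula \eqref{eq-proj} for $f_{ji}$. We conclude by Remark \ref{rem-cover} a).

c) Let $\Y_\alpha\rw\X_\alpha$ be contractible covers. Then $\prod\Y_\alpha$ is the limit, over finite sets $F$ of indices, of $\prod_{\alpha\in F}\Y_\alpha\times\prod_{\alpha\notin F}\X_\alpha$. The transition maps are contractible covers by a), and we apply b) to the projection to $F=\emptyset$. A fibre product over $\X$ is the base change of a product along the diagonal.
\end{proof}

\begin{lemma}\label{lem-dense}
Let $f:\Y\rw\X$ be a contractible cover and let $i:\Y'\rw\Y$ be a subtopos containing $f^*X$ for all $X\in\X$. Then $fi$ is a contractible cover.
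\end{lemma}
\begin{proof}
We have $i_*(fi)^*\simeq f^*$. Hence $(fi)^*$ is fully faithful with left adjoint $f_!i_*$. Since $i_*$ preserves pullbacks, \eqref{eq-proj} for $fi$ is a case of \eqref{eq-proj} for $f$.
\end{proof}

\begin{lemma}\label{lem-presheaf}
Let $p:D\rw C$ be a functor between small $\infty$-categories with terminal objects, which preserves the terminal object. Suppose that for each $d\in D$ restriction of presheaves along $p_d:D_{/d}\rw C_{/pd}$ is fully faithful. Then restriction along $p$ is the inverse image of a contractible cover $\Psh(D)\rw\Psh(C)$.
\end{lemma}
\begin{proof}
The restriction $p^*$ has both adjoints, and $p_!1\simeq1$. It suffices to check \eqref{eq-proj} for $Y=d$ representable. After pulling $A$ back along $pd\rw B$ we may assume that $B=pd$ and that $d\rw p^*pd$ is the unit. Under the equivalences $\Psh(D)_{/d}\simeq\Psh(D_{/d})$ and $\Psh(C)_{/pd}\simeq\Psh(C_{/pd})$, the map \eqref{eq-proj} is then the counit $p_{d!}p_d^*A\rw A$. This is invertible by hypothesis.
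\end{proof}

\section{Covering an $\infty$-topos by a locale}\label{sec-locale}

In this section we prove Theorem \ref{the-cover}. Proposition \ref{pro-poset} treats presheaves and reduces the problem to subtopoi of locales. Proposition \ref{pro-section} handles these.

\subsection{The idea of the construction}
If $C$ has finite limits, a point of $\Psh(C)$ is an ind-object of $C^{op}$. We cover $\Psh(C)$ by a locale of presentations of such objects by cells. Every cell has a name, so that presentations are subsets of a fixed set. Every cell is available under infinitely many names, and this makes the choice of a presentation homotopically unique.

Next consider a subtopos $M[\phi^{-1}]$ of a locale. We adjoin an inverse of $\phi$ one cell at a time. Each step asks for a section of a sheaf $F$ over an open. We present $F$ by a varying simplicial complex and adjoin a nonempty simplex of that complex. These simplices form a locale, which is contractible wherever $\phi$ was already invertible.

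\subsection{Resolution by a poset}

\begin{proposition}\label{pro-poset}
If $C$ is a small $\infty$-category with finite limits, then $\Psh(C)$ has a contractible cover by a locale.
\end{proposition}
\begin{proof}
Regard $E=C^{op}$ as a quasi-category. We define posets $\emptyset=Q_0\subset Q_1\subset\cdots$ and compatible maps $e:NQ_m\rw E$. To obtain $Q_{m+1}$, consider all pairs consisting of a finite down-closed subset $B\subset Q_m$ and an extension of $e|_{NB}$ to the cone $(NB)^{\triangleright}$. For each pair adjoin a new maximal element whose strict predecessors are the elements of $B$. Then $NQ_{m+1}$ is obtained from $NQ_m$ by attaching these cones, and we extend $e$ by the given maps. Put $Q=\bigcup Q_m$.

Let $D$ be the poset of finite down-closed subsets of $Q$. It has finite joins, so $\Psh(D^{op})$ is a locale. Regard the elements of $D$ as subterminal presheaves on $Q$. The colimit-preserving extension $\Psh(Q)\rw\Ind(E)$ of $e$ restricts to a functor
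\[
c:D\rw E,\qquad cB=\colim_{q\in B}e(q),
\]
with the following properties.
\begin{itemize}
\item[i)] $c\emptyset$ is initial, and $c(B\cup B')$ is the pushout of $cB$ and $cB'$ under $c(B\cap B')$.
\item[ii)] For each map $u:cB\rw y$ there are infinitely many $q\in Q\setminus B$ such that $B^+=B\cup\{q\}$ is in $D$ and $u$ is the composite of $cB\rw cB^+$ with an equivalence $cB^+\rw y$.
\end{itemize}
Indeed, the union of two subterminal presheaves is their pushout under the intersection, which gives i). In ii), the map $u$ determines a cone on $e|_{NB}$, and an element $q$ for this cone is adjoined at every sufficiently late stage.

Fix $A\in D$ and put $D'=D_{A/}$ and $E'=E_{cA/}$. By Lemma \ref{lem-presheaf} applied to $c^{op}$, it is enough to show that
\[
c^*:\Fun(E',\Sp)\rw\Fun(D',\Sp)
\]
is fully faithful. Since $c_!$ and $c^*$ preserve colimits, it suffices to check that the counit is invertible on the functors $\Map_{E'}(x,-)$. Its component at $y\in E'$ is
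\begin{equation}\label{eq-counit}
\colim_{(B,u)\in\clK}\Map_{E'}(x,cB)\rw\Map_{E'}(x,y),
\end{equation}
where $\clK=D'\times_{E'}E'_{/y}$ has objects $(B,\,u:cB\rw y)$. Fix $v:x\rw y$. Let $\clF\rw\clK$ be the left fibration whose fibre at $(B,u)$ is the space of lifts of $v$ along $u$. The fibre of \eqref{eq-counit} at $v$ is the classifying space of $\clF$, so we must show that $\clF$ is weakly contractible.

Let $\clK_0\subset\clK$ be the full subcategory on which $u$ is invertible. We claim that, for a finite poset $T$, every functor $T\rw\clK$ admits a natural transformation to a functor with values in $\clK_0$.

Such a functor is a monotone family $(B_s)_{s\in T}$ in $D'$ with a natural transformation $u$ from $cB_\bullet$ to the constant functor at $y$. Let $t\in T$. Apply ii) to $u_t$, choosing $q$ outside all the $B_s$. Put $B'_s=B_s\cup\{q\}$ for $s\geq t$ and $B'_s=B_s$ otherwise. For $s\geq t$ we have $B_s\cap B_t^+=B_t$. Write $t_!:E'\rw\Fun(T,E')$ for the left adjoint to evaluation at $t$; thus $t_!z$ has value $z$ at $s\geq t$ and the initial value $cA$ elsewhere. By i), $cB'_\bullet$ is the pushout of
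\[
cB_\bullet\longleftarrow t_!(cB_t)\longrightarrow t_!(cB_t^+).
\]
Hence $u$ extends to a transformation $cB'_\bullet\rw y$ whose component at $t$ is the equivalence $cB_t^+\rw y$. Perform this step once for each $t$, following a linear extension of the order of $T$. No step changes a component treated earlier. This proves the claim.

Now let $\alpha:T\rw\clF$ be a functor from a finite poset, possibly empty. The object $(A,\,cA\rw y)$ is initial in $\clK$, so the projection of $\alpha$ extends to $\beta:T^{\triangleleft}\rw\clK$. By the claim there is a transformation $\beta\rw\beta'$ with $\beta':T^{\triangleleft}\rw\clK_0$. Its restriction to $T$ lifts along the left fibration to a transformation $\alpha\rw\alpha'$. Over $\clK_0$ the left fibration has contractible fibres, so it is a trivial fibration. Therefore $\alpha'$ extends to $T^{\triangleleft}$. Thus $\clF$ is nonempty and $\alpha$ is null-homotopic, and Lemma \ref{lem-crit} a) applies.
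\end{proof}

\subsection{Locales of witnesses}

\begin{definition}
Let $\Y$ be a subtopos of a locale $M$. A map of locales $M'\rw M$ is \emph{$\Y$-admissible} if $M'\times_M\Y\rw\Y$ is a contractible cover.
\end{definition}

\begin{lemma}\label{lem-witness}
Let $\Y$ be a subtopos of a locale $M$, let $U$ be an open of $M$, and let $\psi:F\rw U$ be a map in $\Sh(M)$ which becomes invertible in $\Y$. There is a $\Y$-admissible map $M'\rw M$ such that $\psi$ has a section in $\Sh(M')$.
\end{lemma}
\begin{proof}
Let $O$ be the poset of opens of $M$, with bottom $0$ and top $1$. The sheaf $F$ is a colimit of opens contained in $U$. Every small $\infty$-category receives a cofinal functor from a poset \cite[\S 4.2.3]{HTT}, so $F\simeq\colim_{r\in R}V_r$ with $R$ a poset and $V_r\leq U$. For a finite subset $k\subset R$ define
\[
U_k=\begin{cases}
1,& k=\emptyset,\\
V_{\min k},& k\text{ a nonempty chain},\\
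0,&\text{otherwise.}
\end{cases}
\]
Then $k\subset l$ implies $U_l\leq U_k$. Let $\Sigma$ be the poset of nonempty finite subsets of $R$ under reverse inclusion, and let $\Sigma_0\subset\Sigma$ consist of the chains. The map $\min:\Sigma_0\rw R$ is cofinal, since the chains $k$ with $r\leq\min k$ form the barycentric subdivision of $R_{\geq r}$. In $\Sh(M)$ the diagram $(U_k)_{k\in\Sigma}$ is left Kan extended from $\Sigma_0$, since a subset of a chain is a chain. Hence
\begin{equation}\label{eq-complex}
F\simeq\colim_{k\in\Sigma}U_k\quad\text{in }\Sh(M).
\end{equation}

Let $O'$ be the poset of pairs $(V,k)$ with $k\subset R$ finite and $V\leq U_k$ an open. Here $(V',l)\leq(V,k)$ means $V'\leq V$ and $l\supset k$. It has the top element $(1,\emptyset)$ and the meets
\[
(V,k)\wedge(V',l)=(V\wedge V'\wedge U_{k\cup l},\;k\cup l).
\]
Let $p:O'\rw O$ be the projection. The functor $O'_{/(V,k)}\rw O_{/V}$ has the fully faithful right adjoint $V'\mapsto(V',k)$. It is therefore a localization, and restriction along it is fully faithful. By Lemma \ref{lem-presheaf}, $\Psh(O')\rw\Psh(O)$ is a contractible cover between locales. Note that $p^*V=(V,\emptyset)$.

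Let $N\in\Psh(O')$ be the subterminal presheaf supported on the pairs $(V,k)$ with $k\neq\emptyset$. There is an inclusion $m:N\rw p^*U$. We have $N\simeq\colim_{k\in\Sigma}(U_k,k)$. In fact, the value of this colimit at $(V,l)$ is the classifying space of the poset of nonempty subsets of $l$. By \eqref{eq-complex}, the sheafification of $p_!N$ is thus $F$.

Define $M'$ to be the subtopos of the locale $M\times_{\Psh(O)}\Psh(O')$ obtained by inverting $m$. It is the equalizer of the two maps to the Sierpi\'nski locale classifying $N$ and $p^*U$, so it is a locale. In $\Sh(M')$ the unit $N\rw p^*p_!N$ becomes a map $U\rw F$. This is a section of $\psi$ because $U$ is subterminal.

It remains to prove admissibility. Let $g:\Y\rw\Psh(O)$ be the inclusion, put $\Y'=\Y\times_{\Psh(O)}\Psh(O')$, and let $h:\Y'\rw\Y$ and $g':\Y'\rw\Psh(O')$ be the projections. Then $h$ is a contractible cover, $g'$ is a subtopos, and
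\[
M'\times_M\Y=\Y'[(g'^*m)^{-1}].
\]
Every base change of $g'^*m$ has the form $Z\times g'^*m$. By Lemma \ref{lem-dense}, Theorem \ref{the-sub} and adjunction, it suffices to show that $h_!(Z\times g'^*m)$ is invertible for all $Z\in\Y'$. This expression preserves colimits in $Z$, so we may take $Z=g'^*(V,k)$. If $k\neq\emptyset$, then $(V,k)\leq N$ and $(V,k)\times m$ is already invertible. If $k=\emptyset$, Theorem \ref{the-bc} and \eqref{eq-proj} give
\[
h_!g'^*(p^*V\times m)\simeq g^*p_!(p^*V\times m)\simeq g^*V\times g^*(p_!N\rw U).
\]
The last factor is the image of $\psi$ in $\Y$, which is invertible.
\end{proof}

\begin{proposition}\label{pro-section}
Let $\Y$ be a subtopos of a locale $M$ and let $\phi:A\rw B$ be a map in $\Sh(M)$ which becomes invertible in $\Y$. There is a $\Y$-admissible map $M'\rw M$ such that $\phi$ has a section in $\Sh(M')$.
\end{proposition}
\begin{proof}
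Apply the small object argument to $B$ in presheaves on the opens of $M$, and sheafify. This expresses $B$ as the colimit of a sequence $\emptyset=B_0\rw B_1\rw\cdots$ in which each map is a pushout of a coproduct of projections $S^{d}\times U\rw U$, with $U$ open and $d\geq-1$. We call these projections cells.

We construct a tower of locales $\cdots\rw M_1\rw M_0=M$ and maps $s_j:B_j\rw A$ over $B$ in $\Sh(M_j)$. Put $\Y_j=M_j\times_M\Y$. Suppose that $M_j$ and $s_j$ are given. Each cell of $B_{j+1}$ determines, by means of $s_j$, a commutative square from $S^d\times U\rw U$ to $\phi$. Equivalently, it determines a map from $U$ to the target of
\begin{equation}\label{eq-diag}
A\rw A^{S^d}\times_{B^{S^d}}B.
\end{equation}
Let $\psi:F\rw U$ be the resulting base change of \eqref{eq-diag}. Its sections are the diagonal fillers of the square. Only finite limits are involved, so this remains true after applying an inverse image functor, and $\psi$ becomes invertible in $\Y_j$.

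Apply Lemma \ref{lem-witness} to each cell, and let $M_{j+1}$ be the fibre product over $M_j$ of the locales obtained. By Proposition \ref{pro-closure} c), $\Y_{j+1}\rw\Y_j$ is a contractible cover. In $\Sh(M_{j+1})$ all the squares have fillers, so $s_j$ extends to a map $s_{j+1}:B_{j+1}\rw A$ over $B$.

Let $M'=\lim M_j$. This is a locale, and $M'\times_M\Y=\lim\Y_j$ is a contractible cover of $\Y$ by Proposition \ref{pro-closure} b). In $\Sh(M')$ the maps $s_j$ and the homotopies $s_{j+1}|_{B_j}\simeq s_j$ define a map $B=\colim B_j\rw A$ over $B$.
\end{proof}

\subsection{The covering theorem}

\begin{theorem}\label{the-cover}
Every $\infty$-topos has a contractible cover by a locale.
\end{theorem}
\begin{proof}
Let $\X$ be a subtopos of $\Psh(C_0)$. Embed $C_0$ fully faithfully in a small $\infty$-category $C$ with finite limits. Right Kan extension makes $\Psh(C_0)$, and hence $\X$, a subtopos of $\Psh(C)$. Pull back the cover $M\rw\Psh(C)$ of Proposition \ref{pro-poset}. We obtain a contractible cover $\Y\rw\X$ in which $\Y=M[\phi^{-1}]$ is a subtopos of a locale.

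By Proposition \ref{pro-section} there is a $\Y$-admissible $M'\rw M$ on which $\phi$ has a section $s$. Put $\Y'=M'\times_M\Y$. Since $\phi$ becomes invertible in $\Y'$, so does $s$. Applying the proposition to $s$, we find a $\Y'$-admissible $M''\rw M'$ on which $s$ has a section. In $\Sh(M'')$ the map $s$ has both a left and a right inverse, so $s$ and $\phi$ are invertible. Therefore
\[
M''\times_{M'}\Y'=M''[\phi^{-1}]=M'',
\]
and $M''\rw\Y'\rw\Y\rw\X$ is a composite of contractible covers.
\end{proof}

\section{Simplicial $\infty$-topoi and their strictification}\label{sec-strict}

In this section we define localic $\infty$-groupoids and prove the main theorem. Lemma \ref{lem-descent} is a descent statement for hypercovers. Proposition \ref{pro-strict} provides hypercovers by strict diagrams of locales.

\subsection{The definition of localic $\infty$-groupoid}

\begin{notation}
For a simplicial object $Z$ of $\Top$ and a simplicial set $S$ put
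\[
Z(S)=\lim_{\Delta^k\rw S}Z_k,\qquad \BB Z=\colim_{[k]\in\Delta^{op}}Z_k,
\]
both computed in $\Top$. The functor $Z(-)$ sends colimits in $\Psh(\Delta)$ to limits. In particular it sends pushouts along monomorphisms to pullbacks. If $Z$ is constant at $\X$, then $\BB Z\simeq\X$, and $Z(S)$ is the power $\X^S$ of $\X$ by the homotopy type of $S$.
\end{notation}

If $G$ is a simplicial locale, then $G(S)$ is the usual limit in $\Loc$. By Section \ref{sbs-topoi}, the underlying $\infty$-category of $\BB G$ is $\lim_{\Delta}\Sh(G_k)$. Its objects are the \emph{equivariant sheaves} on $G$.

\begin{definition}
A \emph{localic $\infty$-groupoid} is a simplicial locale $G$ whose horn maps $G_k\rw G(\Lambda^k_i)$ are open surjections for all $k\geq1$ and $0\leq i\leq k$. It is a \emph{localic $n$-groupoid} if these maps are isomorphisms for $k>n$. We denote by $\LGpd$ the ordinary category of localic $\infty$-groupoids and simplicial maps.
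\end{definition}

The localic $1$-groupoids are the nerves of open localic groupoids.

\subsection{Hypercovers and descent}

\begin{definition}
A map $K\rw Z$ of simplicial objects of $\Top$ is a \emph{hypercover} if, for every inclusion $S\subset S'$ of simplicial sets, the map
\begin{equation}\label{eq-match}
K(S')\rw K(S)\times_{Z(S)}Z(S')
\end{equation}
is a contractible cover.
\end{definition}

\begin{lemma}\label{lem-hyper}\
\begin{itemize}
\item[a)] Hypercovers are stable under composition and base change. If $\cdots\rw K^1\rw K^0$ is a tower of hypercovers with limit $K$, then $K\rw K^0$ is a hypercover.
\item[b)] Let $K\rw Z$ be a hypercover with $K$ a simplicial locale. If $Z$ is constant, the horn maps of $K$ are contractible covers. If $Z$ is constant or is a localic $\infty$-groupoid, then $K$ is a localic $\infty$-groupoid.
\end{itemize}
\end{lemma}
\begin{proof}
a) The first assertion follows from Proposition \ref{pro-closure} a). For the second, $K(S')$ is the limit of the tower $K(S)\times_{K^j(S)}K^j(S')$. Its transition maps are base changes of the maps \eqref{eq-match} for $K^{j+1}\rw K^j$, so Proposition \ref{pro-closure} b) applies.

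b) A horn map of $K$ is the contractible cover \eqref{eq-match} for $\Lambda^k_i\subset\Delta^k$ followed by a base change of the horn map of $Z$. If $Z$ is constant the latter is invertible, since horns are weakly contractible. If $Z$ is a localic $\infty$-groupoid it is an open surjection. Now use Remark \ref{rem-cover} c).
\end{proof}

\begin{lemma}\label{lem-descent}
Let $\pi:K\rw Z$ be a map of simplicial objects of $\Top$. Suppose that all the $\pi_k$ and the map
\[
\rho:K_1\times_{Z_1}Z_0\rw K_0\times_{Z_0}K_0
\]
are contractible covers. Then $\BB K\rw\BB Z$ is an equivalence. This applies to every hypercover, and to the augmented \v{C}ech nerve of a contractible cover.
\end{lemma}
\begin{proof}
Since each $\pi_k^*$ is fully faithful, so is the inverse image $\BB Z\rw\BB K$. Its essential image consists of the compatible families $(Y_k)$ such that each $Y_k$ is in the image of $\pi_k^*$. Let $(Y_k)$ be any object of $\BB K$. As $Y_k$ is an inverse image of $Y_0$ along a vertex map, we need only show that $Y_0$ is in the image of $\pi_0^*$.

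The two inverse images of $Y_0$ on $K_1$ are equivalent, both being $Y_1$. Since $\rho^*$ is fully faithful, we get $\pr_1^*Y_0\simeq\pr_2^*Y_0$ on $K_0\times_{Z_0}K_0$. The projection $\pr_1$ is a contractible cover, so Theorem \ref{the-bc} gives
\[
Y_0\simeq\pr_{1!}\pr_1^*Y_0\simeq\pr_{1!}\pr_2^*Y_0\simeq\pi_0^*\pi_{0!}Y_0.
\]
This proves the first assertion.

For a hypercover, $\pi_k$ is the map \eqref{eq-match} for $\emptyset\subset\Delta^k$, and $\rho$ is a base change of the map \eqref{eq-match} for $\partial\Delta^1\subset\Delta^1$. For a \v{C}ech nerve, $Z$ is constant, $\rho$ is invertible, and the $\pi_k$ are contractible covers by Proposition \ref{pro-closure}.
\end{proof}

\subsection{Strictification of diagrams}
The strictification in \cite{Pa} starts from the free diagram on the underlying family of objects. Since we resolve by covers, we use the cofree diagram.

\begin{proposition}\label{pro-strict}
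Let $J$ be a small ordinary category and let $Z:J\times\Delta^{op}\rw\Top$ be a functor. There are a functor $K:J\times\Delta^{op}\rw\Loc$ and a map $K\rw Z$ which is a hypercover at each object of $J$.
\end{proposition}
\begin{proof}
Put $I=J\times\Delta^{op}$. The forgetful functor
\[
U:\Fun(I,\Top)\rw\Fun(\operatorname{ob}I,\Top)
\]
has a right adjoint $R$, with $(RA)_i=\prod_{i\rw i'}A_{i'}$. By Theorem \ref{the-cover} choose contractible covers $L_i\rw Z_i$ with $L_i$ a locale, and put
\[
Z'=Z\times_{RUZ}RL.
\]
By the triangle identity, $Z'_i\rw Z_i$ factors through $L_i$.

For $j\in J$, the value of the simplicial object $(RA)_{j,\bullet}$ on a simplicial set $S$ is
\[
\prod_{j\rw j'}\ \prod_{r\geq0}\ \prod_{x\in S_r}A_{j',r}.
\]
Indeed this holds for $S=\Delta^k$, and both sides send colimits in $\Psh(\Delta)$ to limits. Hence the map \eqref{eq-match} for $RL\rw RUZ$ at $j$ is a product of identities, for $x\in S_r$, and of the maps $L_{j',r}\rw Z_{j',r}$, for $x\in S'_r\setminus S_r$. By Proposition \ref{pro-closure} c), $RL\rw RUZ$ is a hypercover at each $j$. So is its base change $Z'\rw Z$.

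Repeat the construction to obtain a tower $\cdots\rw Z''\rw Z'\rw Z$, and let $K$ be its limit. By Lemma \ref{lem-hyper} a), $K\rw Z$ is a hypercover at each $j$. For each $i\in I$, $K_i$ is the limit of a tower
\[
\cdots\rw Z''_i\rw L'_i\rw Z'_i\rw L_i\rw Z_i.
\]
It is therefore the limit of the locales $L_i,L'_i,\ldots$, and so it is a locale.
\end{proof}

\subsection{The representation theorem}

\begin{theorem}\label{the-main}\
\begin{itemize}
\item[a)] For every $\infty$-topos $\X$ there is a localic $\infty$-groupoid $G$ with
\[
\X\simeq\BB G=\lim_{[k]\in\Delta}\Sh(G_k).
\]
One can take $G$ to be a hypercover of the constant object $\X$, so that its horn maps are contractible covers.
\item[b)] The functor $\BB:\LGpd\rw\Top$ exhibits $\Top$ as the $\infty$-categorical localization of $\LGpd$ at the maps inducing equivalences on equivariant sheaves.
\end{itemize}
\end{theorem}
\begin{proof}
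a) Apply Proposition \ref{pro-strict} with $J=[0]$ and $Z$ constant at $\X$. Then use Lemmas \ref{lem-hyper} b) and \ref{lem-descent}.

b) Let $\sigma:[m]\rw\Top$, regarded as constant in the simplicial direction. Let $\clF$ be the homotopy fibre of $\Fun([m],\LGpd)\rw\Fun([m],\Top)$ at $\sigma$. By the universal property of colimits, $\clF$ is a full subcategory of $\Fun([m]\times\Delta^{op},\Top)_{/\sigma}$. Its objects are the diagrams $G$ of localic $\infty$-groupoids for which $\BB G\rw\sigma$ is an equivalence. By Lemma \ref{lem-crit} b) it suffices to show that $\clF$ is weakly contractible.

Proposition \ref{pro-strict} with $J=[m]$ gives an objectwise hypercover $H\rw\sigma$ by simplicial locales. As in a), $H$ lies in $\clF$.

Let $t\mapsto G^t$ be a functor from a finite poset $T$ to $\clF$. Apply Proposition \ref{pro-strict} with $J=T\times[m]$ to the diagram $G^t\times_\sigma H$. We obtain diagrams of simplicial locales $K^t$ and maps over $\sigma$
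\[
G^t\longleftarrow K^t\longrightarrow H,
\]
natural in $t$. The left-hand map is an objectwise hypercover by Lemma \ref{lem-hyper} a). Hence $K^t$ lies in $\clF$, by Lemmas \ref{lem-hyper} b) and \ref{lem-descent}. The given functor is thus joined to a constant one by natural transformations, and we conclude by Lemma \ref{lem-crit} a).
\end{proof}

\section{Weakly globular $n$-fold localic groupoids}\label{sec-nfold}

In this section we fix $n\geq1$ and represent $n$-topoi by structures of dimension $n$. The key step is Lemma \ref{lem-drop}: taking fibre products of locales lowers the localic dimension by one.

\subsection{The weak globularity condition for locales}

\begin{definition}
An \emph{$n$-fold localic groupoid} is a functor $W:(\Delta^{op})^n\rw\Loc$ which in each variable is the nerve of an internal groupoid. It is \emph{open} if its face maps are open surjections. We write $\BB W$ for its colimit in $\Top$.

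Every locale, regarded as a $0$-fold groupoid, is called \emph{homotopically discrete}. An $m$-fold localic groupoid is homotopically discrete if, in its last variable, it is the \v{C}ech nerve of a levelwise open surjection onto a homotopically discrete $(m-1)$-fold localic groupoid.

We say that $W$ satisfies the \emph{weak globularity condition} if the $(n-j)$-fold groupoid $W_{k_1,\ldots,k_{j-1},0}$ is homotopically discrete for all $1\leq j<n$ and all $k_1,\ldots,k_{j-1}$.
\end{definition}

This is the weak globularity condition of \cite{Pa}, imposed at each level, with open surjections of locales in place of surjections of sets.

\subsection{Fibre products over an $n$-localic $\infty$-topos}

\begin{lemma}\label{lem-drop}
Let $L_0,\ldots,L_k$ be locales over an $n$-localic $\infty$-topos $\X$. Then $L_0\times_\X\cdots\times_\X L_k$ is $(n-1)$-localic.
\end{lemma}
\begin{proof}
Let $\eta:\T\rw\T'$ be the $(n-1)$-localic reflection of an $\infty$-topos $\T$. Call an object \emph{basic} if it is $(n-2)$-truncated. Thus $\eta^*$ is an equivalence on basic objects, and these generate $\T'$ under colimits. We claim that $\eta^*$ is fully faithful on $(n-1)$-truncated objects. It is enough to show that
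\begin{equation}\label{eq-ff}
\Map(V,A)\rw\Map(\eta^*V,\eta^*A)
\end{equation}
is an equivalence for $V$ basic and $A$ an $(n-1)$-truncated object of $\T'$.

The paths between two maps $V\rw A$ are the sections of a base change $P\rw V$ of the diagonal of $A$. This diagonal is $(n-2)$-truncated, so $P$ is basic. Hence \eqref{eq-ff} is an equivalence on path spaces. It follows that the unit $A\rw\eta_*\eta^*A$ is a monomorphism.

Let $s:\eta^*V\rw\eta^*A$, and let $V'\subset V$ be the preimage of $A$ under the adjoint map $V\rw\eta_*\eta^*A$. Choose a jointly effective epimorphic family $V_i\rw A$ of basic objects. The pullback $\eta^*V\times_{\eta^*A}\eta^*V_i$ is basic. So it is $\eta^*P_i$ for a basic $P_i$, and its projections come from maps $P_i\rw V$ and $P_i\rw V_i$. By construction $P_i\rw V$ factors through $V'$. The $\eta^*P_i$ cover $\eta^*V$, so $\eta^*V'=\eta^*V$. Since $V'$ is basic, $V'=V$. Thus $s$ is in the image of \eqref{eq-ff}, and the claim is proved.

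As $\X$ is $n$-localic, the claim shows that $\Map(\T',\X)\rw\Map(\T,\X)$ is a monomorphism of spaces. Also $\Map(\T',L_i)\simeq\Map(\T,L_i)$. Hence $\T'$ and $\T$ have the same maps to $L_0\times_\X\cdots\times_\X L_k$. This holds for all $\T$, so the fibre product is $(n-1)$-localic.
\end{proof}

\subsection{The representation of $n$-topoi}

\begin{theorem}\label{the-nfold}
Let $\X$ be an $n$-localic $\infty$-topos.
\begin{itemize}
\item[a)] There is a localic $n$-groupoid $H$ with $\X\simeq\BB H$.
\item[b)] There is an open $n$-fold localic groupoid $W$, satisfying the weak globularity condition, with $\X\simeq\BB W$.
\end{itemize}
Consequently, every $n$-topos consists of the equivariant sheaves of $(n-1)$-types on such an $H$, and on such a $W$.
\end{theorem}
\begin{proof}
Let $G\rw\X$ be a hypercover as in Theorem \ref{the-main} a). For a simplicial set $S$ let
\[
G[S]=G(S)\times_{\X^S}\X,
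\]
which is the limit of the $G_k$ over the simplices of $S$, computed in $(\Top)_{/\X}$. The following properties hold.
\begin{itemize}
\item[i)] $G[\emptyset]=\X$, and $G[-]$ sends pushouts along monomorphisms to pullbacks.
\item[ii)] For $S\subset S'$ the map $G[S']\rw G[S]$ is a contractible cover, being a base change of \eqref{eq-match}.
\item[iii)] If $S$ is weakly contractible, then $G[S]=G(S)$ is a locale.
\end{itemize}

a) We have $\partial\Delta^{m+1}=\Lambda^{m+1}_0\cup_{\partial\Delta^m}\Delta^m$. By i), iii), Lemma \ref{lem-drop} and induction, $G[\partial\Delta^m]$ is $(n-m)$-localic for $0\leq m\leq n$. In particular $G[\partial\Delta^{n-1}]$ is $1$-localic.

Put $H_k=G[\sk_{n-1}\Delta^k]$. The faces of $\Delta^k$ of dimension at most $n-1$ which contain the vertex $0$ generate a cone. The skeleton $\sk_{n-1}\Delta^k$ is obtained from this cone by attaching finitely many $(n-1)$-simplices along their boundaries. On applying $G[-]$, each attachment is a fibre product with the locale $G_{n-1}$ over $G[\partial\Delta^{n-1}]$. By iii) and Lemma \ref{lem-drop}, $H_k$ is a locale.

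For finite $S$ the canonical map $G[\sk_{n-1}S]\rw H[S]$ is an equivalence. Indeed this holds for $\emptyset$ and for simplices, and both sides send cell attachments to pullbacks. So the horn maps of $H$ are the maps
\[
G[\sk_{n-1}\Delta^k]\rw G[\sk_{n-1}\Lambda^k_i].
\]
They are contractible covers by ii), and for $k>n$ they are isomorphisms because the two skeleta coincide. By ii) again, $H_k\rw\X$ and $H_1\rw H_0\times_\X H_0$ are contractible covers. Lemma \ref{lem-descent} gives $\BB H\simeq\X$.

b) Let $\bar k$ be the discrete simplicial set $\{0,\ldots,k\}$ and let $\star$ denote the join. For $0\leq m\leq n$ define an $m$-simplicial object of $\Top$ by
\[
W^{(m)}_{k_1,\ldots,k_m}=G[\bar k_1\star\cdots\star\bar k_m].
\]
Thus $W^{(0)}=\X$. We show that $W=W^{(n)}$ has the required properties.

For simplicial sets $S$ and $S'$, the join $S\star\bar k\star S'$ consists of $k+1$ copies of $S\star\Delta^0\star S'$ glued along $S\star S'$. By i), the simplicial object $[k]\mapsto G[S\star\bar k\star S']$ is the \v{C}ech nerve of
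\begin{equation}\label{eq-cech}
G[S\star\Delta^0\star S']\rw G[S\star S'].
\end{equation}
By ii) and iii), \eqref{eq-cech} is a contractible cover by a locale. Hence each $W^{(m)}$ is a groupoid object in each variable. Moreover, for $m\geq1$, each term of $W^{(m)}$ is a fibre power of a locale over a term of $W^{(m-1)}$. By Lemma \ref{lem-drop} and induction, the terms of $W^{(m)}$ are $(n-m)$-localic. So $W$ is an $n$-fold localic groupoid, and it is open by ii).

By Lemma \ref{lem-descent}, the colimit of $W^{(m)}$ in its last variable is $W^{(m-1)}$. Taking these colimits in turn gives $\BB W\simeq\X$.

Finally, fix $j$ and $k_1,\ldots,k_{j-1}$. For $j\leq m\leq n$, the joins defining $W^{(m)}_{k_1,\ldots,k_{j-1},0}$ have a factor $\Delta^0$, so they are weakly contractible. By iii), this object is an $(m-j)$-fold localic groupoid. For $m>j$ it is, by \eqref{eq-cech}, the \v{C}ech nerve of a levelwise open surjection onto $W^{(m-1)}_{k_1,\ldots,k_{j-1},0}$. By induction on $m$ it is homotopically discrete. The case $m=n$ is the weak globularity condition.

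The last assertion follows from Section \ref{sbs-locales} a), since an equivariant sheaf is $(n-1)$-truncated exactly when its components are.
\end{proof}

\end{document}
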